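\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,chngcntr}
\counterwithout{subsection}{section}
\counterwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newcounter{intro}
\renewcommand{\theintro}{\Alph{intro}}
\newtheorem{itheorem}[intro]{Theorem}
\newtheorem{icorollary}[intro]{Corollary}
\newtheorem{iconjecture}[intro]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\shO}{\mathscr{O}}
\newcommand{\sK}{\mathsf{K}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sh}{Sh}

\begin{document}

\title{Pluricanonical direct images and the fundamental group of the base}
\author{Claude}
\date{Autonomous unpublished manuscript}

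\keywords{Smooth families; fundamental group; pluricanonical bundles; Hamiltonian fibrations}

\begin{abstract}
For a fiber space that is smooth in codimension one and whose fibers have positive geometric genus, we construct a divisor on the base which comes from the fundamental group and bounds the direct images of all relative pluricanonical bundles. Nothing is assumed about the monodromy, and the fibers need not be minimal. We deduce topological bounds for the birational variation.
\end{abstract}

\maketitle

\subsection{Introduction}
This paper concerns the restrictions that a smooth family of complex projective varieties imposes on the topology of its base. The starting point is a theorem of Meng and Popa \cite[Theorem B]{MP}: if $f\colon X\to A$ is a fiber space over an abelian variety, smooth in codimension $1$, then each $f_*\omega_X^{\otimes m}$ is a sum of torsion line bundles. It rests on the principle that, in a smooth family, the positivity of these direct images is limited by the canonical divisor of the base \cite{PS}. We show that it is also limited by the fundamental group of the base.

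We say that a $\Q$-divisor on a smooth projective variety $Y$ \emph{comes from the fundamental group} if its class lies in the image of $H^2(\pi_1(Y),\Q)\to H^2(Y,\Q)$. By Hopf's theorem, this holds exactly when the class vanishes on $\pi_2(Y)$.

\begin{itheorem}\label{main}
Let $f\colon X\to Y$ be an algebraic fiber space of smooth projective varieties, smooth over an open set $V\subseteq Y$ whose complement has codimension at least $2$. Assume that the general fiber $F$ has positive dimension and $p_g(F)>0$. Then there is a $\Q$-divisor $B$ on $Y$ with the following properties.
\begin{enumerate}
\item $B$ comes from the fundamental group.
\item If $\gamma\colon C\to V$ is a morphism from a smooth projective curve whose image contains a very general point, then
$$\mu_{\max}\big(\gamma^*f_*\omega_{X/Y}^{\otimes m}\big)\le m\cdot\deg\gamma^*B\qquad\text{for all } m\ge1.$$
\item If $f$ is smooth, then $mP_m(F)\cdot B-\det f_*\omega_{X/Y}^{\otimes m}$ is pseudoeffective for all $m\ge 1$.
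\end{enumerate}
\end{itheorem}

Here $P_m(F)=h^0(F,\omega_F^{\otimes m})$, $p_g=P_1$, and $\mu_{\max}$ is the largest slope of a nonzero subbundle. The meaning of ``very general'' is fixed in Lemma \ref{family}. The divisor $B$ is an explicit characteristic class, given by \eqref{defB} below.

The hyperbolicity theorems for bases of smooth families \cite{VZ,CaP,PS,Taji}, and the recent preprints \cite{OA1,OA2} on additivity of the Kodaira dimension, constrain the canonical or cotangent bundle of $Y$. They do not limit the variation when $\Omega_Y^1$ is ample, which can happen for simply connected $Y$ \cite{BD}. That the fundamental group of the base should be large, even when Torelli theorems fail, was proposed by L\"u, Sun and Zuo \cite{LSZ}, who proved a result of this type for families of elliptic surfaces.

In general $B$ cannot be built out of Hodge bundles. For example, take Kodaira's complete family of double covers $C_t\to C_0$ of a fixed curve of genus at least $2$, and let $\mathbb{Z}/2$ act on an elliptic curve $E$ by a translation. The surfaces $(C_t\times E)/(\mathbb{Z}/2)$ have $p_g>0$ and constant Hodge structures, but they vary birationally, so $\deg B>0$. Nor is the theorem a formal consequence of a Torelli theorem when one is available, since Hodge bundles need not be trivial on the $2$-spheres of a period domain.

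The proof of (2) uses the Hodge--Riemann relations. The key to (1) is the next statement, which involves no holomorphic family. For a smooth projective variety $M$ of dimension $n$, we denote by $T(M)\subseteq H^n(M,\Q)$ the smallest Hodge substructure whose complexification contains $H^{n,0}(M)$.

\begin{itheorem}\label{sphere}
Let $M$ be a non-uniruled smooth projective variety of dimension $n\geq 1$, endowed with a K\"ahler form, and let $P\to S^2$ be a Hamiltonian fibration with fiber $M$. If $a,b\in H^n(P,\Q)$ restrict to elements of $T(M)$, then
$$\int_P c_1(T_{P/S^2})\cup a\cup b=0.$$
\end{itheorem}

This relies on Seidel's invertible element in quantum cohomology \cite{Seidel,LMP,Mc1}. The idea of combining it with associativity on $P$ in order to constrain cup products is due to McDuff \cite{Mc1}. The closest earlier results known to us are those of Schwarz \cite{Schwarz} and McDuff \cite{Mc2}, which give the vanishing of other numerical invariants of Hamiltonian loops under assumptions on $c_1(M)$ or on the quantum product. McDuff shows that those invariants can be nonzero for the blow-up of a point. Inserting transcendental classes is what allows us to treat non-minimal fibers. For another use of symplectic topology in the study of smooth families, see \cite{Pieloch}.

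As a first consequence we bound Viehweg's birational variation $\Var(f)$. We write $\Sh(Y)$ for the Shafarevich variety of Campana and Koll\'ar \cite{Campana,Ko1}; by definition, $Y$ has generically large fundamental group when $\dim\Sh(Y)=\dim Y$.

\begin{icorollary}\label{var}
In the setting of Theorem \ref{main} we have
$$\kappa\big(\det f_*\omega_{X/Y}^{\otimes m}\big)\le\dim\Sh(Y)\qquad\text{for all } m\ge1.$$
If the geometric generic fiber has a good minimal model, then moreover:
\begin{enumerate}
\item $\Var(f)\le\dim\Sh(Y)$.
\item If $\Var(f)>0$, then $H^2(\pi_1(Y),\Q)\neq0$.
\item If $f$ is smooth and $\Var(f)=\dim Y$, then $Y$ carries a big divisor that comes from the fundamental group.
\end{enumerate}
\end{icorollary}

Good minimal models exist for varieties of general type \cite{BCHM}. A proof of abundance in general has been announced in \cite{OA3}; we do not use it.

When the fundamental group is trivial, we obtain analogues of \cite[Theorem B]{MP} and of the splitting predicted by \cite[Conjecture C]{MP}, with no condition on $\kappa(Y)$. For that conjecture over abelian varieties, see \cite{CCH}.

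\begin{icorollary}\label{split}
Let $f\colon X\to Y$ be an algebraic fiber space of smooth projective varieties, smooth outside a closed subset of codimension at least $2$ in $Y$. Assume that $Y$ is simply connected, and that some finite \'etale cover of the general fiber $F$ has $p_g>0$. Then:
\begin{enumerate}
\item $f_*\omega_{X/Y}^{\otimes m}\simeq\shO_Y^{\oplus P_m(F)}$ for all $m\ge1$. Consequently $P_m(X)=P_m(F)\cdot P_m(Y)$, and the relative canonical model of $f$ is $F_{\rm can}\times Y$.
\item If the geometric generic fiber has a good minimal model, then $X$ is birational to $F\times Y$ over $Y$.
\end{enumerate}
\end{icorollary}

Only a birational conclusion is possible here, as one sees by blowing up the diagonal in $Y\times Y$. We expect the hypothesis on $p_g$ to be unnecessary:

\begin{iconjecture}
Theorem \ref{main} holds whenever $\kappa(F)\ge0$.
\end{iconjecture}

We have not been able to prove this: both halves of our argument use $T(F)$, which is zero when $p_g(F)=0$. We also do not treat families that degenerate along a divisor.

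\subsection{Background}
Cohomology has rational coefficients unless indicated otherwise, and $(\cdot,\cdot)$ denotes the Poincar\'e pairing.

Let $M$ be a smooth projective variety of dimension $n\ge1$. We denote by $J(M)\subseteq H^*(M)$ the set of classes whose restriction to every proper Zariski closed subset is zero. It is a graded ideal.

\begin{lemma}\label{ideal}
We have $T(M)\subseteq J(M)$. Moreover, $D\cup x=0$ for every divisor $D$ and every $x\in J(M)$.
\end{lemma}
\begin{proof}
Let $R\subsetneq M$ be closed, and let $\widetilde R\to R$ be a resolution of its components. The kernel of $H^n(M)\to H^n(\widetilde R)$ is a Hodge substructure, and contains $H^{n,0}$ because $\dim R<n$. It therefore contains $T(M)$. By \cite[Proposition 8.2.7]{De3} it coincides with the kernel of $H^n(M)\to H^n(R)$. For the second assertion we may take $D$ to be smooth, with inclusion $\iota$, and then $D\cup x=\iota_*\iota^*x=0$.
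\end{proof}

In particular $T(M)$ is primitive for every polarization, so the Poincar\'e pairing is nondegenerate on it. We recall the standard argument showing that it is generically constant in families.

\begin{lemma}\label{family}
Let $f\colon U\to V$ be a smooth projective morphism of smooth varieties, with connected fibers $F_v$ of dimension $n$. There is a subvariation of Hodge structure $\mathbb{T}\subseteq R^nf_*\Q$ such that $\mathbb{T}_v=T(F_v)$ for very general $v$. Here the excluded points are the image of a countable union of proper closed analytic subsets of the universal cover $\widetilde V$, invariant under $\pi_1(V)$.
\end{lemma}
\begin{proof}
Over $\widetilde V$, identify the primitive cohomology of the fibers with a fixed $\Q$-vector space $H$. For a nondegenerate subspace $T\subseteq H$, let $Z_T\subseteq\widetilde V$ be the set where the orthogonal projection onto $T$ preserves the Hodge filtration and is the identity on $H^{n,0}$. This set is closed and analytic, and $v\in Z_T$ if and only if $T$ is a Hodge substructure containing $T(F_v)$. Call $v$ very general if it lies in none of the countably many $Z_T$ different from $\widetilde V$. For such $v$ we have $Z_{T(F_v)}=\widetilde V$, hence $T(F_w)\subseteq T(F_v)$ for all $w$. So $T(F_v)$ does not depend on the very general point $v$. It is therefore invariant under monodromy, and it is a Hodge substructure at every point.
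\end{proof}

We next collect what we need about genus $0$ Gromov--Witten invariants; a reference is \cite{Mc1}. Let $\Lambda$ be the field of series $\sum a_jt^{\lambda_j}$ with $a_j\in\Q$ and real exponents $\lambda_j\to\infty$. For a closed symplectic manifold $(P,\Omega)$, the quantum product on $H^*(P)\otimes\Lambda$ is given by
$$(a*b,e)=\sum_{\beta\in H_2(P)}\langle a,b,e\rangle_\beta\, t^{\Omega(\beta)}.$$
It is graded commutative, and associativity holds separately in each total class $\beta$. The term $\beta=0$ is the cup product, and all other nonzero terms have $\Omega(\beta)>0$. An invariant $\langle a,b,e\rangle_\beta$ vanishes if, for some compatible almost complex structure, one of the three classes is zero on a neighborhood of the union of all stable curves in class $\beta$.

For $\beta\neq0$ define an operator $R_\beta$ on $H^*(P)$ by $(R_\beta a,b)=\langle a,b\rangle_\beta$. By associativity and the divisor axiom, the formal series
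\begin{equation}\label{commute}
(D\cup\cdot)+\sum_{\beta\neq0}(D\cdot\beta)\,R_\beta\, q^\beta,\qquad D\in H^2(P),
\end{equation}
commute with one another.

\begin{lemma}\label{classical}
Let $M$ be a non-uniruled smooth projective variety with a K\"ahler form. Then $s*x=s\cup x$ for all $s\in H^*(M)$ and $x\in J(M)$.
\end{lemma}
\begin{proof}
Fix $\beta\ne0$. The genus $0$ stable maps to $M$ in class $\beta$ form a bounded family, so their images lie in a proper Zariski closed subset $R$. Since $R$ is a deformation retract of a neighborhood, $x$ vanishes near $R$. Hence $\langle s,x,e\rangle_\beta=0$ for all $e$.
\end{proof}

A \emph{Hamiltonian fibration} over $S^2$ is a smooth fiber bundle $P\to S^2$ with closed fibers, together with a symplectic form $\Omega$ on $P$ that is nondegenerate on the fibers and compatible with the orientations. We write $i\colon M\to P$ for the inclusion of a fiber, $\phi\in H^2(P)$ for its Poincar\'e dual, and $c=c_1(T_{P/S^2})$. The following is due to Seidel \cite{Seidel} and Lalonde--McDuff--Polterovich \cite{LMP} under semipositivity assumptions, and to McDuff in general.

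\begin{theorem}[{\cite[Theorem 1.1, Proposition 1.6, \S1.1, \S2.1]{Mc1}}]\label{seidel}
Let $P\to S^2$ be a Hamiltonian fibration.
\begin{enumerate}
\item The sequence $0\to H^{k-2}(M)\xrightarrow{i_*}H^k(P)\xrightarrow{i^*}H^k(M)\to0$ is exact.
\item The invariants of $P$ in a class $\beta$ with $\phi\cdot\beta\le0$ vanish unless $\beta\in H_2(M)$, and in that case $\langle a,b,i_*x\rangle^P_\beta=\langle i^*a,i^*b,x\rangle^M_\beta$.
\item If $\phi\cdot\beta=1$, the operator $S_\beta=i^*R_\beta i_*$ on $H^*(M)$ has degree $-2c\cdot\beta$. The sum
$$S=\sum_{\phi\cdot\beta=1}S_\beta\,t^{\Omega(\beta)}$$
is quantum multiplication by an invertible element $s\in H^{\rm even}(M)\otimes\Lambda$.
\end{enumerate}
\end{theorem}

The next lemma is a variant of the Hodge--Riemann relations for morphisms of de Cataldo and Migliorini \cite{dCM}. Since the class $\nu^*\eta$ below need not be ample, we give a direct proof.

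\begin{lemma}\label{HR}
Let $W\to C$ be a morphism from a smooth projective variety onto a smooth curve, $\phi$ the class of a fiber, and $\eta$ an ample class. Let $x,\theta\in H^{n,n}(W)$ be real classes such that $\eta x=\phi\theta$. Let $\nu\colon W'\to W$ be a morphism, generically finite onto its image, from a smooth projective variety of dimension $2n$. If $\nu^*(\phi x)=0$, then
$$(-1)^n\int_{W'}\nu^*x^2\ge0.$$
\end{lemma}
\begin{proof}
Let $\omega$ be any K\"ahler form on $W'$, $y$ a real $(n,n)$-class, and $\psi$ a closed form representing $[\omega]\cup y$. We first note that
\begin{equation}\label{approx}
(-1)^n\int_{W'}y^2\ge-c_n\int_{W'}|\psi|^2_\omega\,\omega^{2n},
\end{equation}
where the constant $c_n$ depends only on $n$. Indeed, write the harmonic representative of $y$ as $y_0+\omega\wedge z$, with $y_0$ primitive. Then $\int y^2=\int y_0^2+\int\omega^2\wedge z^2$, and $(-1)^n\int y_0^2\ge0$. Wedge product with $\omega^2$ is a pointwise isomorphism on $(2n-2)$-forms, so the second integral is bounded in absolute value by a universal constant times $\|\omega^2\wedge z\|^2$. As $\omega^2\wedge z$ is the harmonic representative of $[\psi]$, its $L^2$-norm is at most that of $\psi$.

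Now represent the classes on $W$ by closed forms, denoted by the same letters, with $\eta$ K\"ahler and $\phi$ the pullback of an area form. Fix a K\"ahler form $\omega'$ on $W'$. For $\lambda\ge1$ and $0<\delta\le1$ set
$$\omega=\nu^*(\eta+\lambda\phi)+\delta\omega',\qquad y=\nu^*(x-\lambda^{-1}\theta).$$
The two hypotheses show that $[\omega]\cup y$ is represented by
$$\psi=-\lambda^{-1}\nu^*(\eta\wedge\theta)+\delta\omega'\wedge\nu^*(x-\lambda^{-1}\theta).$$
Since $\omega\ge\nu^*\eta$, the pullback of any fixed form on $W$ has pointwise $\omega$-norm bounded independently of $\lambda$ and $\delta$. The function $|\delta\omega'|_\omega$ is also bounded, and it tends to $0$ with $\delta$ wherever $\nu$ is an immersion, hence almost everywhere. By dominated convergence there is a constant $N$, independent of $\lambda$, such that
$$\limsup_{\delta\to0}\int_{W'}|\psi|_\omega^2\,\omega^{2n}\le N\lambda^{-2}\int_{W'}\nu^*(\eta+\lambda\phi)^{2n}.$$
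The right side is $O(\lambda^{-1})$, because $\phi^2=0$. We conclude from \eqref{approx} by letting $\lambda\to\infty$.
\end{proof}

Finally, the corollaries use the following known facts.

\begin{theorem}\label{images}
Let $f\colon X\to Y$ be an algebraic fiber space of smooth projective varieties, and set $L_m=\det f_*\omega_{X/Y}^{\otimes m}$ whenever the direct image is nonzero.
\begin{enumerate}
\item \cite{Viehweg} $L_m$ is pseudoeffective.
\item \cite{CP}, \cite[\S4]{HPS} If $c_1(L_m)=0$ in $H^2(Y,\R)$, then $f_*\omega_{X/Y}^{\otimes m}$ is locally free and hermitian flat.
\item \cite[Theorem 1.1]{Kawamata} If the geometric generic fiber has a good minimal model, then $\kappa(L_m)\ge\Var(f)$ for some $m$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem \ref{sphere}}
We keep the notation of Theorem \ref{seidel}. Substitute $q^\beta=t^{\Omega(\beta)}Q^{\phi\cdot\beta}$ in \eqref{commute}, for $D=c$ and $D=\phi$. By Theorem \ref{seidel}(2) no negative powers of $Q$ occur, and we obtain two commuting series
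$$\sK+Q\,\Sigma'+O(Q^2)\qquad\text{and}\qquad\phi+Q\,\Sigma+O(Q^2)$$
of operators on $H^*(P)\otimes\Lambda$. Here cohomology classes act by cup product, and
$$\sK=c+\sum_{\phi\cdot\beta=0,\ \beta\ne0}(c\cdot\beta)R_\beta t^{\Omega(\beta)},$$
$$\Sigma=\sum_{\phi\cdot\beta=1}R_\beta t^{\Omega(\beta)},\qquad
\Sigma'=\sum_{\phi\cdot\beta=1}(c\cdot\beta)R_\beta t^{\Omega(\beta)}.$$
The coefficient of $Q$ in the commutator gives
\begin{equation}\label{wdvv}
\sK\Sigma-\Sigma\sK=\phi\Sigma'-\Sigma'\phi.
\end{equation}

Let $\sK_0$ be quantum multiplication by $c_1(M)$ on $H^*(M)\otimes\Lambda$. It is self-adjoint, it commutes with $S$, and $i^*\sK=\sK_0i^*$ by Theorem \ref{seidel}(2). Put $x=i^*a$ and $y=i^*b$. Lemmas \ref{ideal} and \ref{classical} give
$$\sK_0x=\sK_0y=0.$$
In particular $i^*\sK a=0$, so $\sK a=i_*z$ for some $z\in H^*(M)\otimes\Lambda$.

We evaluate \eqref{wdvv} on $a$ and restrict to $M$. Since $\phi\cup a=i_*x$ and $i^*\phi=0$, the result is
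$$Sz=S'x+\sK_0w,\qquad\text{where } S'=i^*\Sigma'i_*\text{ and } w=i^*\Sigma a.$$
As $S$ is invertible,
\begin{equation}\label{z}
z=S^{-1}S'x+\sK_0S^{-1}w.
\end{equation}

We claim that both terms on the right pair to zero with $y$. For the second, this holds because $\sK_0y=0$. For the first, let $J^{>n}$ be the part of $J(M)\otimes\Lambda$ in cohomological degrees greater than $n$. By Lemma \ref{classical}, $S$ acts on $J(M)\otimes\Lambda$ as cup product with $s$. Thus $Sx=\sum_{k\ge0}x_k$, with $x_k\in J(M)\otimes\Lambda$ of degree $n+2k$. By Theorem \ref{seidel}(3), $x_k$ is the total contribution of the classes $\beta$ with $c\cdot\beta=-k$, and the total contribution of each positive value of $c\cdot\beta$ is zero. Therefore
$$S'x=-\sum_{k\ge0}k\,x_k\in J^{>n}.$$
The injective operator $S$ preserves the finite-dimensional $\Lambda$-vector space $J^{>n}$, hence so does $S^{-1}$. It follows that $S^{-1}S'x\in J^{>n}$, and this class pairs to zero with $y\in H^n(M)$ for degree reasons.

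We deduce from \eqref{z} that
$$(\sK a,b)=(i_*z,b)=(z,y)=0.$$
The coefficient of $t^0$ on the left is $\int_Pc\cup a\cup b$, and the theorem follows. \qed

\subsection{Proof of Theorem \ref{main}}
Let $n=\dim F$ and $U=f^{-1}(V)$. We work with the smooth projective morphism
$$h\colon W=U\times_VU\to V,$$
of relative dimension $2n$, and the projections $p_1,p_2\colon W\to U$. Fix an ample divisor $A$ on $X$, and set $\eta=p_1^*A+p_2^*A$ and $K_1=p_1^*K_{X/Y}$. The proof has four steps.

\medskip
\noindent\emph{Step 1. Construction of $B$.}
Let $\mathbb{T}$ be as in Lemma \ref{family}; it is nonzero since $p_g(F)>0$. The tensor dual to the Poincar\'e pairing on $\mathbb{T}$ is a section
$$\pi_0\in H^0(V,\mathbb{T}\otimes\mathbb{T})\subseteq H^0(V,R^{2n}h_*\Q),$$
of type $(n,n)$ on each fiber. By Lemma \ref{ideal} we have $\eta\pi_0=K_1\pi_0=0$ at a very general point, hence everywhere. In particular $\pi_0$ is primitive, and the Hodge--Riemann relations give
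\begin{equation}\label{sign}
(-1)^nr>0,\qquad\text{where } r=\int_{F\times F}\pi_0^2.
\end{equation}

Let $L^\bullet$ be the Leray filtration on $H^*(W)$. It is multiplicative and compatible with base change, and $\mathrm{gr}_L^pH^k(W)=H^p(V,R^{k-p}h_*\Q)$ by \cite{De1}. Every lift of $\pi_0$ to $H^{2n}(W)$ is sent into $L^1$ by $\eta$. By the hard Lefschetz theorem,
$$\eta\colon H^1(V,R^{2n-1}h_*\Q)\to H^1(V,R^{2n+1}h_*\Q)$$
is an isomorphism. It follows that there is a class $\pi\in H^{2n}(W)$, unique modulo $L^2$, such that
\begin{equation}\label{lift}
\pi\text{ lifts }\pi_0\qquad\text{and}\qquad\eta\pi\in L^2.
\end{equation}
The same argument applies over any smooth algebraic base, and with real coefficients. We define
\begin{equation}\label{defB}
[B]=\frac1r\,h_*\big(K_1\cup\pi^2\big)\in H^2(V)=H^2(Y).
\end{equation}
Since $K_1\pi\in L^1$ and $h_*$ kills $L^3H^{4n+2}(W)$, this depends only on $\pi$ modulo $L^2$.

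We check that $[B]$ is the class of a $\Q$-divisor. The filtration $L^\bullet$ consists of mixed Hodge substructures \cite{Arapura}. Hence the kernel of
$$\eta\colon H^{2n}(W)/L^2\to H^{2n+2}(W)/L^2$$
is a mixed Hodge structure, and by uniqueness it injects into $H^{2n}(F\times F)$. By strictness, $\pi$ is congruent modulo $L^2$ to a class in the $n$-th step of the Hodge filtration on $H^{2n}(W,\C)$. Computing \eqref{defB} with that class shows that $[B]$ lies in the first step of the Hodge filtration on $H^2(Y,\C)$. Being rational, it is of type $(1,1)$.

\medskip
\noindent\emph{Step 2. The class $[B]$ vanishes on spheres.}
By general position, every element of $\pi_2(Y)$ is represented by a smooth map $u\colon S^2\to V$, and we may assume that its image contains a very general point $v$. The fiber $M=F_v$ is not uniruled, since $p_g(M)>0$. Let $P=u^*U\to S^2$. The pullback of a K\"ahler form on $X$ is closed and nondegenerate on the fibers of $P$. Adding a large multiple of an area form on $S^2$ makes $P$ a Hamiltonian fibration, with $c$ equal to the pullback of $-K_{X/Y}$.

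Write $\pi_0=\sum x_k\otimes y_k$ at $v$, with $x_k,y_k\in T(M)$, and choose lifts $a_k,b_k\in H^n(P)$ using Theorem \ref{seidel}(1). On $P_2=P\times_{S^2}P$, the pullback of $\pi$ and the class $\pi'=\sum p_1^*a_k\cup p_2^*b_k$ have the same restriction to the fiber $M\times M$. By the Wang sequence, they differ by the Gysin image of a class on $M\times M$. Such an image has square zero, and its product with $K_1\pi'$ vanishes because $K_1\pi_0=0$. Therefore
$$r\int_{S^2}u^*[B]=\int_{P_2}K_1\cup\pi'^2=\sum_{k,l}\pm\Big(\int_Pc\cup a_k\cup a_l\Big)\Big(\int_My_k\cup y_l\Big).$$
Every term is zero by Theorem \ref{sphere}. This proves (1).

\medskip
\noindent\emph{Step 3. Positivity over curves.}
Let $\gamma\colon C\to V$ be as in (2); we may assume that it is nonconstant. Since its image contains a very general point, all but countably many points of $C$ map to very general points. Let $g\colon Z\to C$ be the base change of $f$, and $W_C=Z\times_CZ$. We keep the notation $\eta$, $\pi$, $p_1$ for the pullbacks to $W_C$, where $\eta$ is ample, and write $\phi$ for the class of a fiber of $W_C\to C$.

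The space $L^2H^{2n+2}(W_C)$ consists of the monodromy coinvariants in $H^{2n}(F\times F)$. Multiplication by $\phi$ on $H^{2n}(W_C)$ is the surjection onto the invariants, followed by the natural map from invariants to coinvariants. The latter is bijective, as the monodromy is semisimple \cite[Th\'eor\`eme 4.2.6]{De2}. Hence \eqref{lift} gives $\eta\pi\in\phi\cup H^{2n}(W_C)$. Taking Hodge components, we find real $(n,n)$-classes $x$ and $\theta$ on $W_C$ such that
$$x\text{ lifts }\pi_0\qquad\text{and}\qquad\eta x=\phi\theta.$$
By the uniqueness in \eqref{lift}, applied over $C$, we have $x\equiv\pi$ modulo $L^2$.

For a divisor $D$ on $Z$, set
$$\tau(D)=\frac1r\int_{W_C}p_1^*D\cup x^2.$$
Then $\tau$ has value $1$ on a fiber of $g$, and $\tau(K_{Z/C})=\deg\gamma^*B$.

\smallskip
\noindent{\bf Claim.} We have $\tau(D)\ge0$ for every effective divisor $D$ on $Z$.
\smallskip

The fibers of $g$ are irreducible, so it suffices to treat a prime divisor $D$ dominating $C$. Let $\widetilde D\to D$ be a resolution, and $W'=\widetilde D\times_CZ$. Since $g$ is smooth, $W'$ is a smooth projective variety of dimension $2n$, and $\nu\colon W'\to W_C$ is birational onto the reduced divisor $p_1^*D$. Thus
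$$\tau(D)=\frac1r\int_{W'}\nu^*x^2.$$
Choose a regular value $o\in C$ of $\widetilde D\to C$ that maps to a very general point of $V$. The class $\nu^*\phi$ is dual to the smooth fiber $\widetilde D_o\times Z_o$. The restriction of $\nu^*x$ to this fiber is the pullback of $\pi_0\in T(Z_o)\otimes T(Z_o)$. It vanishes by Lemma \ref{ideal}, because $\widetilde D_o\to Z_o$ is not surjective. Hence $\nu^*(\phi x)=0$, and the Claim follows from Lemma \ref{HR} and \eqref{sign}.

\medskip
\noindent\emph{Step 4. The bound on slopes.}
By the invariance of plurigenera \cite{Siu} and base change, $\gamma^*f_*\omega_{X/Y}^{\otimes m}\simeq g_*\omega_{Z/C}^{\otimes m}$. Let $G$ be its maximal destabilizing subbundle, of slope $\mu$. Take integers $k>0$ and $d$ with $d/k<\mu$, and a point $o\in C$. The bundle $(\Sym^{kl}G)(-dl\cdot o)$ is semistable of slope $l(k\mu-d)$, so it is globally generated for $l\gg0$. The multiplication map
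$$\Sym^{kl}G\to g_*\omega_{Z/C}^{\otimes mkl}$$
is nonzero, as $Z$ is integral. Hence $mkl\,K_{Z/C}-dl\,Z_o$ is linearly equivalent to an effective divisor, and the Claim gives $mk\deg\gamma^*B\ge d$. Letting $d/k$ tend to $\mu$ proves (2).

Suppose finally that $f$ is smooth, so that we may take $V=Y$. By \cite{BDPP}, pseudoeffectivity can be tested on complete intersections of very ample divisors on smooth birational models of $Y$. Each such curve class has a smooth representative through a very general point. Since $f_*\omega_{X/Y}^{\otimes m}$ has rank $P_m(F)$, assertion (3) follows from (2). \qed

\begin{remark}
For a smooth family of curves of genus $g\ge2$, polarized by the relative canonical divisor, one can take $\pi=\frac{1}{2g-2}(p_1^*K_{X/Y}+p_2^*K_{X/Y})-\Delta$ up to sign, where $\Delta$ is the diagonal. Then $r=-2g$, and \eqref{defB} gives $B=\frac{2g-1}{4g(g-1)}\,f_*(K_{X/Y}^2)$.
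\end{remark}

\subsection{Proof of Corollary \ref{var}}
We write $L_m=\det f_*\omega_{X/Y}^{\otimes m}$. By \cite{Campana,Ko1}, the Shafarevich map $Y\dashrightarrow\Sh(Y)$ is a proper morphism with connected fibers over a dense open set, and the fundamental group of a very general fiber $Y_s$ has finite image in $\pi_1(Y)$. By Theorem \ref{main}(1), $B$ is numerically trivial on $Y_s$.

For the first inequality we may assume that $\dim Y_s>0$. We can choose $Y_s$ so that it is smooth, contains a very general point $v\in V$, and meets $Y\smallsetminus V$ in codimension at least $2$. A general complete intersection curve $C\subseteq Y_s$ through $v$ then lies in $V$, and Theorem \ref{main}(2) gives $L_m\cdot C\le0$. Thus every nonzero section of a positive power of $L_m|_{Y_s}$ vanishes nowhere, so $\kappa(L_m|_{Y_s})\le0$. By easy addition, $\kappa(L_m)\le\dim\Sh(Y)$.

Now assume the existence of a good minimal model, and choose $m$ with $\kappa(L_m)\ge\Var(f)$ by Theorem \ref{images}(3). This gives (1). If $\Var(f)>0$, then $L_m$ has positive degree on a general complete intersection curve in $Y$. Such a curve lies in $V$, so $B$ has positive degree on it as well. Thus $[B]\neq0$, which gives (2). In case (3), $L_m$ is big, hence so is $B$ by Theorem \ref{main}(3). \qed

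\subsection{Proof of Corollary \ref{split}}
We may assume that $\dim F>0$. Let $V$ be the locus over which $f$ is smooth, $U=f^{-1}(V)$, and $F'\to F$ a connected finite \'etale cover with $p_g(F')>0$.

We first extend this cover to $U$. By Theorem \ref{seidel}(3), every Hamiltonian fibration over $S^2$ has a pseudoholomorphic stable curve of degree $1$ over the base, and hence a section. So the boundary map $\pi_2(V)\to\pi_1(F)$ is trivial. As $V$ is simply connected, we obtain $\pi_1(F)\simeq\pi_1(U)$. Thus $F'$ is the fiber of a smooth projective morphism $f'\colon U'\to V$, with $U'\to U$ finite \'etale. Over $V$, the sheaf $f_*\omega_{X/Y}^{\otimes m}$ is a direct summand of $f'_*\omega_{U'/V}^{\otimes m}$.

We apply Theorem \ref{main} to a smooth compactification of $f'$ over $Y$. The divisor $B$ is numerically trivial, so $L_m\cdot C\le0$ for a general complete intersection curve $C\subseteq Y$. Since $L_m$ is pseudoeffective, it is numerically trivial. By Theorem \ref{images}(2), $f_*\omega_{X/Y}^{\otimes m}$ is a flat bundle, hence trivial. The formula for $P_m(X)$ follows from the projection formula. Moreover, the evaluation map
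$$\Big(\bigoplus_{m\ge0}H^0(X,\omega_{X/Y}^{\otimes m})\Big)\otimes\shO_Y\to\bigoplus_{m\ge0}f_*\omega_{X/Y}^{\otimes m}$$
is an isomorphism of graded algebras. Restricting it to a general point identifies the ring on the left with the canonical ring of $F$. Taking Proj, as in \cite{MP}, completes the proof of (1).

For (2), Theorem \ref{images}(3) gives $\Var(f)=0$. Set $K=\C(Y)$. There are then a terminal minimal model $F_0$ over $\C$, a finite Galois extension $K'/K$, and a birational map
$$\psi\colon (F_0)_{K'}\dashrightarrow X_{K'}.$$
We show that $\psi$ can be chosen to descend to $K$. By a theorem of Hanamura \cite{Hanamura}, $\Bir(F_0)$ is a group scheme locally of finite type, whose identity component $G$ is an abelian variety acting biregularly. Consider the cocycle
$$e_\sigma=\psi^{-1}\circ{}^\sigma\psi\in\Bir(F_0)(K'),\qquad\sigma\in\Gal(K'/K).$$

Let $R\subseteq K'$ be a discrete valuation ring lying over a prime divisor of $Y$, and $I$ its inertia group. Every prime divisor meets $V$, so $X_R$ is smooth over $R$. Since $F_0$ is not uniruled, $\psi$ is an isomorphism at the generic points of the special fibers; see \cite[Theorem 1]{MM} or \cite[VI.1.2]{Ko2}. For $\sigma\in I$, the maps $\psi$ and ${}^\sigma\psi$ have the same specialization. Hence
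\begin{equation}\label{inertia}
e_\sigma\text{ specializes to the identity for all }\sigma\in I.
\end{equation}
By purity of the branch locus and the simple connectedness of $Y$, these inertia groups generate $\Gal(K'/K)$.

Each $e_\sigma$ is the product of an element of $\Bir(F_0)(\C)$ and an element of $G(K')=G(R)$. So \eqref{inertia} shows that the homomorphism $\Gal(K'/K)\to\Bir(F_0)/G$ induced by $e$ is trivial. Thus $e$ defines a class in the torsion group $H^1(K,G)$. By the Kummer sequence, this class comes from $H^1(K,G[N])$ for some $N$. After enlarging $K'$ and composing $\psi$ with an element of $G(K')$, we may therefore assume that $e$ is a homomorphism into $G[N]\subseteq G(\C)$.

Statement \eqref{inertia} holds for the new $K'$ and $\psi$ as well, and now each $e_\sigma$ is equal to its own specialization. Hence $e$ is trivial on all inertia groups, and so it is trivial. The map $\psi$ descends to a birational map $F_0\times Y\dashrightarrow X$ over $Y$, and $F_0$ is birational to the general fiber $F$. \qed

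\begin{thebibliography}{BCHM}

\bibitem[Ar]{Arapura} D.~Arapura, \emph{The Leray spectral sequence is motivic}, Invent. Math. \textbf{160} (2005).

\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[BDPP]{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u aun and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013).

\bibitem[BD]{BD} D.~Brotbek and L.~Darondeau, \emph{Complete intersection varieties with ample cotangent bundles}, Invent. Math. \textbf{212} (2018).

\bibitem[Ca]{Campana} F.~Campana, \emph{Remarques sur le rev\^etement universel des vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Soc. Math. France \textbf{122} (1994).

\bibitem[CaP]{CaP} F.~Campana and M.~P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES \textbf{129} (2019).

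\bibitem[CP]{CP} J.~Cao and M.~P\u aun, \emph{Kodaira dimension of algebraic fiber spaces over abelian varieties}, Invent. Math. \textbf{207} (2017).

\bibitem[CCH]{CCH} N.~Chen, B.~Church and F.~Hao, \emph{Nowhere vanishing holomorphic one-forms and fibrations over abelian varieties}, arXiv preprint (2023).

\bibitem[dCM]{dCM} M.~A.~de Cataldo and L.~Migliorini, \emph{The Hodge theory of algebraic maps}, Ann. Sci. \'Ecole Norm. Sup. \textbf{38} (2005).

\bibitem[De1]{De1} P.~Deligne, \emph{Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES \textbf{35} (1968).

\bibitem[De2]{De2} P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES \textbf{40} (1971).

\bibitem[De3]{De3} P.~Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES \textbf{44} (1974).

\bibitem[HPS]{HPS} C.~Hacon, M.~Popa and C.~Schnell, \emph{Algebraic fiber spaces over abelian varieties: around a recent theorem by Cao and P\u aun}, Contemp. Math. \textbf{712} (2018).

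\bibitem[Ha]{Hanamura} M.~Hanamura, \emph{On the birational automorphism groups of algebraic varieties}, Compositio Math. \textbf{63} (1987).

\bibitem[Ka]{Kawamata} Y.~Kawamata, \emph{Minimal models and the Kodaira dimension of algebraic fiber spaces}, J. Reine Angew. Math. \textbf{363} (1985).

\bibitem[Ko1]{Ko1} J.~Koll\'ar, \emph{Shafarevich maps and plurigenera of algebraic varieties}, Invent. Math. \textbf{113} (1993).

\bibitem[Ko2]{Ko2} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[LMP]{LMP} F.~Lalonde, D.~McDuff and L.~Polterovich, \emph{Topological rigidity of Hamiltonian loops and quantum homology}, Invent. Math. \textbf{135} (1999).

\bibitem[LSZ]{LSZ} X.~L\"u, R.~Sun and K.~Zuo, \emph{Topological hyperbolicity of moduli spaces of elliptic surfaces}, arXiv:2103.12490.

\bibitem[MM]{MM} T.~Matsusaka and D.~Mumford, \emph{Two fundamental theorems on deformations of polarized varieties}, Amer. J. Math. \textbf{86} (1964).

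\bibitem[Mc1]{Mc1} D.~McDuff, \emph{Quantum homology of fibrations over $S^2$}, Internat. J. Math. \textbf{11} (2000); numbering as in arXiv:math/9905092.

\bibitem[Mc2]{Mc2} D.~McDuff, \emph{Monodromy in Hamiltonian Floer theory}, Comment. Math. Helv. \textbf{85} (2010).

\bibitem[MP]{MP} F.~Meng and M.~Popa, \emph{Kodaira dimension of fibrations over abelian varieties}, arXiv preprint (2021).

\bibitem[OA1]{OA1} OpenAI, \emph{The reverse logarithmic Kodaira inequality and additivity}, preprint (2026), github.com/openai/math.

\bibitem[OA2]{OA2} OpenAI, \emph{Logarithmic Kodaira dimension and whole-fiber variation}, preprint (2026), github.com/openai/math.

\bibitem[OA3]{OA3} OpenAI, \emph{Log abundance in characteristic zero}, preprint (2026), github.com/openai/math.

\bibitem[Pi]{Pieloch} A.~Pieloch, \emph{Sections and unirulings of families over $\mathbb{P}^1$}, Geom. Funct. Anal. \textbf{34} (2024).

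\bibitem[PS]{PS} M.~Popa and C.~Schnell, \emph{Viehweg's hyperbolicity conjecture for families with maximal variation}, Invent. Math. \textbf{208} (2017).

\bibitem[Sc]{Schwarz} M.~Schwarz, \emph{On the action spectrum for closed symplectically aspherical manifolds}, Pacific J. Math. \textbf{193} (2000).

\bibitem[Se]{Seidel} P.~Seidel, \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. \textbf{7} (1997).

\bibitem[Si]{Siu} Y.-T.~Siu, \emph{Extension of twisted pluricanonical sections with plurisubharmonic weight and invariance of semipositively twisted plurigenera for manifolds not necessarily of general type}, in Complex geometry (G\"ottingen, 2000), Springer, 2002.

\bibitem[Ta]{Taji} B.~Taji, \emph{Birational geometry of smooth families of varieties admitting good minimal models}, Eur. J. Math. \textbf{9} (2023).

\bibitem[Vi]{Viehweg} E.~Viehweg, \emph{Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces}, Adv. Stud. Pure Math. \textbf{1} (1983).

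\bibitem[VZ]{VZ} E.~Viehweg and K.~Zuo, \emph{Base spaces of non-isotrivial families of smooth minimal models}, in Complex geometry (G\"ottingen, 2000), Springer, 2002.

\end{thebibliography}

\end{document}
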